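\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}
\declaretheorem[numberwithin=section]{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcounter{claimcounter}
\newenvironment{claim}{\refstepcounter{claimcounter}\par\smallskip\noindent\textbf{Claim \theclaimcounter:}\space}{\par}
\newenvironment{claimproof}{\par\noindent\textbf{Proof:}\space}{\hfill$\blacksquare$\par\smallskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}

\title[Crossing number and triangulation size]{Crossing number is at most exponential in the size of a triangulation}
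\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every triangulation of the 3-sphere with $t$ tetrahedra has a polytopal subdivision with $2^{O(t)}$ tetrahedra. This closes the gap between King's bounds of $2^{\Omega(t)}$ and $2^{O(t^2)}$. We also show that a knot whose exterior can be triangulated with $t$ tetrahedra has crossing number $2^{O(t)}$, which is again best possible, and we bound the crossing number of a hyperbolic knot in terms of its volume and its short geodesics. We do this by building a maximal collection of normal spheres one at a time, and charging each sphere only for the tetrahedra in which it is the first to have a quadrilateral.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A knot can be described by a diagram or by a triangulation of its exterior. A diagram with $c$ crossings is easily converted into a triangulation with $O(c)$ tetrahedra. In the other direction the size can grow exponentially (Example~\ref{ex:torus}), and we ask whether it can grow any faster.

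The underlying question is about triangulations of $S^3$. A triangulation is \emph{polytopal} if it is isomorphic to the boundary complex of a convex 4-polytope. A link in the 1-skeleton of a polytopal triangulation with $N$ tetrahedra can be drawn in $\RR^3$ with $O(N)$ straight segments, so its crossing number is $O(N^2)$. An arbitrary triangulation becomes polytopal after it is subdivided, and the problem is to determine how much subdivision is needed.

King showed that a link in the 1-skeleton of a triangulation of $S^3$ with $t$ tetrahedra has crossing number less than $2^{810t^2}$~\cite{KingSize}. He then showed that $2^{O(t^2)}$ local subdivisions make the triangulation polytopal, and gave examples that need $2^{\Omega(t)}$ of them~\cite{KingPolytopal}. We know of no improvement to either exponent since. Our first result is that the lower bound gives the true rate of growth. Throughout, $C$ denotes a universal constant.

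\begin{restatable}{theorem}{thmpolytopal}\label{thm:polytopal}
Every triangulation of $S^3$ with $t$ tetrahedra has a polytopal subdivision with at most $C^t$ tetrahedra. Every link in its 1-skeleton has crossing number at most $C^t$.
\end{restatable}

Second, we consider a knot $K$ given only by its exterior. Write $c(K)$ for its crossing number.

\begin{restatable}{theorem}{thmknot}\label{thm:knot}
If the exterior of a knot $K\subset S^3$ has a triangulation with $t$ tetrahedra, then $c(K)\leq C^t$.
\end{restatable}

This does not follow directly from Theorem~\ref{thm:polytopal}. Jaco and Sedgwick showed that the meridian can be found by normal surface theory~\cite{JacoSedgwick}, but their method only bounds its length by an exponential in $t$. Filling in the solid torus and applying King's theorem then gives a doubly exponential bound, which is the best that we can extract from the literature. Dunfield, Obeidin and Rudd give a practical method for computing a diagram from an exterior~\cite{DOR}, and the size of triangulations of $S^3$ that contain a given knot is studied in~\cite{LinSpreer}.

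Infinitely many links can share an exterior, so a bound for links must involve the meridians. It turns out to depend on them only polynomially.

\begin{restatable}{theorem}{thmlink}\label{thm:link}
Suppose that the exterior of a link $L\subset S^3$ has a triangulation with $t$ tetrahedra, in whose boundary the meridians are represented by closed edge paths of lengths $\ell_1,\ldots,\ell_k$. Then $c(L)\leq C^t(\ell_1\cdots\ell_k)^C$.
\end{restatable}

As a consequence, the crossing number of a hyperbolic knot is controlled by its geometry.

\begin{restatable}{theorem}{thmhyp}\label{thm:hyp}
There is a constant $\epsilon\in(0,1)$ such that every hyperbolic knot $K$ satisfies
\[ c(K)\leq C^{\vol(S^3-K)}\prod_\gamma \ell(\gamma)^{-C}, \]
where $\gamma$ runs over the primitive closed geodesics in $S^3-K$ of length $\ell(\gamma)<\epsilon$.
\end{restatable}

Theorems~\ref{thm:polytopal} and~\ref{thm:knot} are sharp apart from the value of $C$, which we do not estimate. The product in Theorem~\ref{thm:hyp} is needed: twist knots have bounded volume, and their crossing numbers grow like the inverse square root of the length of their shortest geodesics.

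\begin{remark}
King's \emph{polytopality} of a triangulation is the least number of critical points of a height function on its dual graph. Apply Theorem~\ref{thm:polytopal} to the barycentric subdivision and use a linear function on the resulting polytope. This shows that the polytopality is at most $C^t$. The number of local subdivisions that King needs is quadratic in the polytopality~\cite{KingPolytopal}, so it too is $2^{\Theta(t)}$ in the worst case.
\end{remark}

Our starting point is the method by which Jackson bounds a maximal collection of vertical annuli in a Seifert fibered space~\cite[\S4]{Jackson}, which develops ideas of King and of Lackenby~\cite{Lackenby}. One finds the surfaces in turn, and after each cut merges all the parallel parts of the complement into $I$-bundles. What remains has size $O(t)$, however large the surfaces are. Each new surface therefore multiplies the total size by at most $C^t$, and $O(t)$ surfaces give $C^{t^2}$. The same exponent appears, for the same reason, in Mijatovi\'c's bound on Pachner moves~\cite{Mijatovic}.

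We show that for spheres these factors can be amortised. If one of the $I$-bundles has a base that is not a disc, then there is a new sphere that costs only a constant factor. If not, there is a new sphere that costs a factor of $C^q$, where $q$ is the number of tetrahedra in which it has the first quadrilateral. These numbers $q$ sum to at most $t$. The first step is a form of the exchange operation of Jaco and Tollefson~\cite{JacoTollefson}, and the second uses Tollefson's quadrilateral coordinates~\cite{Tollefson}. That a tetrahedron is used up once it contains a quadrilateral is the principle behind Jaco and Rubinstein's crushing~\cite{JacoRubinstein}.

After giving some background in Section~\ref{sec:background}, we find these two kinds of sphere in Section~\ref{sec:region} and assemble them in Section~\ref{sec:collection}. In Section~\ref{sec:polytopal} we show that cutting along them makes the triangulation collapsible, and deduce Theorem~\ref{thm:polytopal}. In Section~\ref{sec:links} we show that a long layered solid torus counts as a bounded number of weighted tetrahedra, which gives the other three theorems. We leave the piecewise linear constructions to two appendices.

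\section{Background and conventions}\label{sec:background}

\subsection{Triangulations and normal surface theory}

A \emph{triangulation} of a compact orientable 3-manifold is a finite collection of tetrahedra with affine identifications of their faces. It need not be a simplicial complex, although its second barycentric subdivision is. A \emph{subdivision} is required to be linear in each tetrahedron.

A surface is \emph{normal} if it meets each tetrahedron in the usual triangles and quadrilaterals. It is \emph{almost normal} if it is normal except that one tetrahedron contains a single octagon together with triangles. The \emph{size} $s(F)$ of such a surface is its number of discs. Its Euler characteristic is a linear function of the numbers of discs of each type. As $S^3$ contains no projective plane, a closed surface in $S^3$ with positive Euler characteristic has a sphere component.

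\begin{theorem}[Rubinstein~\cite{Rubinstein}, Thompson~\cite{Thompson}]\label{thm:RT}
Let $\Sigma$ be a maximal collection of disjoint normal spheres, no two normally parallel, in a triangulated closed 3-manifold. If a component of the complement of $\Sigma$ is a ball that contains no vertex, then it contains an almost normal sphere.
\end{theorem}

See also \cite[\S5]{JacoRubinstein} for triangulations that are not simplicial. We use the estimate of Hass, Lagarias and Pippenger~\cite[\S6]{HLP} in a form that keeps track of individual columns.

\begin{lemma}\label{lem:linear}
Let $A$ be an integer matrix with $d$ columns, whose $j$th column has $\ell^1$ norm at most $\alpha_j$, where $\alpha_j\geq1$. Every non-negative integer solution of $Ax=0$ is a sum of non-negative integer solutions whose entries are at most $d\,\alpha_1\cdots\alpha_d$.
\end{lemma}

\begin{proof}
By Cramer's rule and Hadamard's inequality, each extremal ray of the cone of non-negative solutions has an integer generator with entries at most $\alpha_1\cdots\alpha_d$. Write $x=\sum r_iv_i$ with $r_i\geq0$, using at most $d$ such generators. Then $x$ is the sum of $\lfloor r_i\rfloor$ copies of each $v_i$ and the integer solution $\sum(r_i-\lfloor r_i\rfloor)v_i$.
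\end{proof}

\subsection{Layered solid tori}\label{sec:layered}

We follow~\cite{JacoSedgwick}. A one-vertex triangulation of the torus has two triangles. A normal multicurve in it is determined by a triple, which counts the arcs at the corners of either triangle. The trivial curve is $(1,1,1)$. The essential components are parallel, and their number is the greatest common divisor of the differences of the three entries.

A \emph{layer} is a tetrahedron $0123$ in which the edge $02$ is identified with $31$, and $03$ with $21$. Its \emph{top} $012\cup013$ and its \emph{bottom} $023\cup123$ are one-vertex tori, and slopes on the two are naturally identified. We record curves on the top by the corners $0,1,2$ of $012$, and curves on the bottom by the corners $0,2,3$ of $023$.

A normal or almost normal surface has the same number $u$ of triangles at the vertices $0$ and $1$ of a layer, and the same number $v$ at $2$ and $3$. Let $y_1,y_2,y_3$ count its quadrilaterals of types $01|23$, $02|13$ and $03|12$. An octagon has the same arcs as two quadrilaterals of different types, and we count it in that way. The curves on the top and on the bottom are then
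\begin{equation}\label{eq:layer}
(u+y_3,\ u+y_2,\ v+y_1)\qquad\text{and}\qquad(u+y_1,\ v+y_3,\ v+y_2).
\end{equation}

For coprime $p>q\geq1$, the \emph{layered solid torus} $V(p,q)$ is a stack of at most $p$ layers. Its boundary is the top of the outermost layer, whose edges $01,02,03,23$ meet the meridian $p+q$, $p$, $q$ and $p-q$ times. In this layer the meridian is $(p,q,0)$ on the top and $(q,p-q,0)$ on the bottom. If $(p,q)=(2,1)$, the bottom faces are glued together by $023\mapsto312$. Otherwise the bottom is glued to the boundary of the layered solid torus whose parameters are $q$ and $p-q$, in decreasing order.

In the innermost layer, the gluing forces the first two entries of the bottom triple to be equal, and the edge $03$ is isotopic to the core. Let $a$ and $b$ be the classes of the edges $03$ and $23$ of this layer, oriented so that $02$ has class $a+b$. Each layer covers one of the two lighter edges beneath it and creates the sum of the other two. Thus no slope is created twice or covered twice. Every edge is a non-negative combination of $a$ and $b$ with coefficients summing to at most $p+q$, so two edge slopes have intersection number at most $4p^2$.

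\begin{example}\label{ex:torus}
Give the Heegaard torus of $S^3$ a one-vertex triangulation in which the two meridians are edges. After attaching $m$ layers we can reach an edge whose slope is a ratio of consecutive Fibonacci numbers of index at least $m$. Attach $m$ more layers to return to the original triangulation, and fill in the two solid tori. The result is a triangulation of $S^3$ with $2m+O(1)$ tetrahedra. One of its edges is a torus knot whose genus, and hence crossing number, is exponential in $m$. The exterior of this knot can also be triangulated with $O(m)$ tetrahedra.
\end{example}

\subsection{Conventions and notation}

The value of $C$ may change from one occurrence to the next. We write $\poly(N)$ for a quantity bounded by a universal polynomial in $N$, and $|x|$ for the sum of the entries of a non-negative vector $x$. \emph{Parallel} always means normally parallel when it refers to surfaces.

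\section{Small spheres in a complementary region}\label{sec:region}

Fix a triangulation $\T$ of $S^3$. A \emph{system} is a collection of disjoint normal spheres, no two of them parallel, that includes the link of each vertex. In this section we fix a system $\Sigma$ and look for a small sphere to add to it.

\subsection{Parallelity pieces}

The system cuts each edge into \emph{segments}, and each face into three corner triangles, some rectangles and one hexagon. It cuts each tetrahedron into \emph{cells}. There are four corner tetrahedra, and some \emph{parallel cells} between discs of the same type. If the tetrahedron contains no quadrilateral, there is also one \emph{central cell}, bounded by four normal triangles and four hexagons. Otherwise there are two \emph{prisms}, each bounded by two normal triangles, a quadrilateral, two hexagons and two rectangles. Central cells and prisms are \emph{gut cells}.

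The closures of the components of $S^3-\Sigma$ are \emph{regions}. The corner tetrahedra make up one region around each vertex, and the other regions are \emph{inner}. Let $R$ be an inner region. A regular neighbourhood in $R$ of its segments, rectangles and parallel cells is an $I$-bundle with horizontal boundary in $\del R$. As in~\cite{Jackson}, its components are \emph{parallelity pieces}.

\begin{lemma}\label{lem:pieces}
Each parallelity piece is a product $P\times I$, where $P$ is a planar surface with non-empty boundary. In particular, $R$ contains a gut cell.
\end{lemma}

\begin{proof}
A twisted bundle contains a vertical M\"obius band. Its boundary bounds a disc in $\del R$, which gives a projective plane in $S^3$. So the piece is a product, and $P$ embeds in a sphere. If $P$ were closed, two spheres of $\Sigma$ would be parallel.
\end{proof}

A \emph{gut disc} is a normal disc of $\del R$ that lies in the boundary of a gut cell of $R$. Let $\Gamma\subset\del R$ be the graph that has a vertex in each gut disc and an edge crossing each normal arc that is a side of a hexagon. The horizontal boundary of the parallelity pieces is the complement of a regular neighbourhood of $\Gamma$. Thus $\Gamma$ meets every component of $\del R$. If all the bases $P$ are discs, then it meets each component in a connected graph.

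Let $F$ be a normal or almost normal surface in the interior of $R$. A disc of $F$ in a gut cell either is parallel to a gut disc, or is a quadrilateral or octagon in a central cell. Write $h(\delta)$ for the number that are parallel to the gut disc $\delta$, and $x$ for the vector that counts the discs of the second kind. Let $e$ be an edge of $\Gamma$ from $\delta$ to $\delta'$. Counting the arcs at the corresponding corner of the hexagon from both sides gives
\begin{equation}\label{eq:jump}
h(\delta')-h(\delta)=j_e(x).
\end{equation}
Here the \emph{jump} $j_e(x)$ is the number of these arcs that $x$ contributes on the side of $\delta$, minus the number on the side of $\delta'$. A quadrilateral has four arcs and an octagon has eight, so $\sum_e|j_e(x)|\leq8|x|$.

Conversely, suppose that non-negative integers $x$ and $h$ satisfy~\eqref{eq:jump}, and that the discs counted by $x$ can be made disjoint. They define a surface in the gut cells, which meets each vertical boundary annulus of each parallelity piece in some number of essential curves. It extends by horizontal sheets to a closed surface exactly when this number is the same for all the annuli of each piece. The extension is unique, and the condition is automatic when all the bases are discs.

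Adding a parallel copy of a component $S$ of $\del R$ increases $h$ by one on $S$ and changes nothing else. So $F$ has a component parallel to $S$ if and only if $h$ is positive on every gut disc of $S$. We call a sphere in $R$ \emph{new} if it is not parallel to a component of $\del R$. A new normal sphere is not parallel to any sphere of $\Sigma$.

The \emph{multiplicity} $m(F)$ is the largest number of discs of $F$ in one cell. The number of sheets in a parallelity piece can be read off on a segment of a gut cell. Also, $R$ has at most $s(\Sigma)$ cells, since each cell has at least two normal discs in its boundary. Hence
\begin{equation}\label{eq:mult}
m(F)\leq4\max h+2|x|\qquad\text{and}\qquad s(F)\leq m(F)\,s(\Sigma).
\end{equation}

\begin{lemma}\label{lem:cheap}
If some parallelity piece of $R$ has a base that is not a disc, then $R$ contains a new normal sphere of multiplicity at most $8$.
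\end{lemma}

\begin{proof}
Let the piece be $P\times I$. Let $c$ be a curve in the interior of $P$ that is parallel to a boundary component, and put $c_i=c\times\{i\}$ for $i=0,1$. Each side of $c$ contains a boundary component of $P$, and each boundary component of $P\times\{i\}$ runs alongside $\Gamma$. So every component of $\del R-(c_0\cup c_1)$ contains a vertex of $\Gamma$.

Choose discs $D_0$ and $D_1$ in $\del R$, bounded by $c_0$ and $c_1$, that leave these curves on opposite sides of $c$. If $D_0\cup D_1$ covers a component of $\del R$, replace both discs by their complements in that sphere, which are disjoint. In either case every component of $\del R$ has a vertex of $\Gamma$ outside $D_0\cup D_1$.

Push $D_0$ and $D_1$ into $R$ and join them by a horizontal sheet over a neighbourhood of $c$. This gives an immersed sphere made of normal discs. It has $x=0$, and $h$ is the sum of the indicator functions of $D_0$ and $D_1$. The embedded normal surface $F$ with the same numbers of discs has $\chi(F)=2$, and $m(F)\leq8$ by~\eqref{eq:mult}. As $h$ vanishes somewhere on each component of $\del R$, no component of $F$ is parallel to $\del R$. Take a sphere component.
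\end{proof}

\subsection{Blocks}

The next definition is only needed for Section~\ref{sec:links}. For Theorem~\ref{thm:polytopal}, every unit may be taken to be a single tetrahedron.

\begin{defn}\label{def:block}
A \emph{block of weight $w$} is a set $B$ of at most $w$ tetrahedra of $\T$, connected through their faces, with the following property. If a normal or almost normal sphere meets $B$ in anything other than triangles, then:
\begin{enumerate}
\item it has quadrilaterals in every tetrahedron of $B$;
\item the vector that counts them is an integer multiple of an integer vector $z$ with $|z|\leq w$;
\item the prisms that these quadrilaterals determine in $B$ fall into at most two sets, each connected through hexagons.
\end{enumerate}
A \emph{unit} is either a block or a single tetrahedron, which has weight $1$.
\end{defn}

Fix a partition of the tetrahedra of $\T$ into $n$ units, of weights $w_1,\ldots,w_n$. A unit is \emph{fresh} if $\Sigma$ has no quadrilateral in it. The central cells are exactly those of the tetrahedra in fresh units. The \emph{support} of a sphere in $R$ is the set of fresh units in which it has a quadrilateral or an octagon.

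\begin{lemma}\label{lem:support}
Suppose that every parallelity piece of $R$ has a disc as its base. Let $S$ be a new normal or almost normal sphere in $R$, with support $J$. Then $J$ is not empty, and $R$ contains a new normal or almost normal sphere $S'$, with support contained in $J$, such that
\[ m(S')\leq34\prod_{j\in J}64w_j^2. \]
If $S$ is normal then so is $S'$.
\end{lemma}

\begin{proof}
In each component of $\del R$, the graph $\Gamma$ is connected and planar. So for given $x$, equation~\eqref{eq:jump} has a solution $h$ if and only if the jumps sum to zero around each face of $\Gamma$. We call these conditions the \emph{face equations}. When they hold, there is a unique solution whose minimum on each component of $\del R$ is zero. Let $F(x)$ be the corresponding surface. It has no component parallel to $\del R$. As $\max h\leq8|x|$, we have $m(F(x))\leq34|x|$.

Let $x_S$ be the vector of $S$. Since $S$ is connected and new, $S=F(x_S)$. In particular $x_S\neq0$, so $J$ is not empty.

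For each $j\in J$, the part of $x_S$ in the $j$th unit is an integer multiple of a vector $z_j$ with $|z_j|\leq w_j$. Consider the vectors $x=\sum_{j\in J}a_jz_j$. Each edge of $\Gamma$ has two sides, so the column of the face equations that belongs to $a_j$ has $\ell^1$ norm at most $16w_j$. By Lemma~\ref{lem:linear}, $x_S$ is a sum of solutions $x_i$ of this form with
\[ |x_i|\leq\Bigl(\sum_{j\in J}w_j\Bigr)|J|\prod_{j\in J}16w_j\leq\prod_{j\in J}64w_j^2. \]
Each $x_i$ uses only disc types that occur in $S$, and has no more octagons than $S$ does.

The functions $h$ of the surfaces $F(x_i)$ add up to a non-negative solution of~\eqref{eq:jump} for $x_S$. So $\sum_iF(x_i)$ is $S$ together with some parallel copies of components of $\del R$, and therefore $\sum_i\chi(F(x_i))\geq2$. Let $S'$ be a sphere component of some $F(x_i)$ with positive Euler characteristic.
\end{proof}

\section{A complete collection of spheres of exponential size}\label{sec:collection}

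A \emph{complete collection} consists of a maximal system $\Sigma$, together with one almost normal sphere in each inner region of $\Sigma$ that has connected boundary.

\begin{prop}\label{prop:collection}
Let $\T$ be a triangulation of $S^3$ that is partitioned into $n$ units, and let $W$ be the product of their weights. Then $\T$ has a complete collection of size at most $C^nW^5$.
\end{prop}

\begin{proof}
Start with the system of vertex links, which has size at most $4\sum w_j\leq4\cdot2^nW$. We enlarge it by the following two steps for as long as we can.
\begin{enumerate}
\item If some parallelity piece has a base that is not a disc, add the sphere from Lemma~\ref{lem:cheap}. By~\eqref{eq:mult}, this multiplies the size of the system by at most $9$.
\item Otherwise, suppose that some inner region contains a new normal sphere. Choose one whose support $J$ is minimal under inclusion, and add the sphere $S'$ from Lemma~\ref{lem:support}. This multiplies the size by at most $\prod_{j\in J}2200w_j^2$.
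\end{enumerate}

In step (2), the support of $S'$ is all of $J$, by minimality. So the units in $J$ cease to be fresh, and the sets $J$ for different steps are disjoint. Together these steps multiply the size by at most $2200^nW^2$.

At every stage, the gut cells of a unit fall into at most two sets that are connected through hexagons. By Lemma~\ref{lem:pieces}, there are therefore at most $2n$ inner regions. Each step increases their number by one, so there are at most $2n$ steps. Those of the first kind multiply the size by at most $9^{2n}$.

The final system $\Sigma$ is maximal, and all its parallelity pieces have discs as bases. An inner region with connected boundary is a ball, so it contains an almost normal sphere by Theorem~\ref{thm:RT}. Apply Lemma~\ref{lem:support} to this sphere. The result is new, so by maximality it is not normal. It is thus an almost normal sphere of multiplicity at most $34\cdot64^nW^2$. These spheres lie in different regions, so their total size is at most $34\cdot64^nW^2s(\Sigma)$.
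\end{proof}

\section{Existence of a small polytopal subdivision}\label{sec:polytopal}

Let $\Sigma^+$ be a complete collection, with maximal system $\Sigma$. Cutting $\T$ along $\Sigma^+$ gives a cell complex $\CC$ with $O(s(\Sigma^+))$ cells, each with boundedly many faces. Its edges are the segments and the normal arcs.

There is one new kind of 3-cell. An octagon splits a central cell into two \emph{octagon cells}, each of which meets $\Sigma^+$ in the octagon and two triangles. Each of these triangles is joined to the octagon by three segments, which are connected through rectangles. The one remaining segment has both ends on the octagon, and we call it \emph{short}.

\begin{defn}
A \emph{deduction} for a cell complex is an ordering of its edges in which each edge $e$ satisfies one of the following.
\begin{enumerate}
\item[(a)] It joins two components of the graph formed by all the vertices and the earlier edges.
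\item[(b)] It lies in a simple cycle in the boundary of a cell, taken before any identifications, and all the other edges of this cycle are earlier. No cell may be used for more than one edge.
\end{enumerate}
\end{defn}

At each stage of a deduction, every loop in the edges listed so far is null-homotopic in the union of those edges and the cells used so far. For simplicial spheres, this notion is closely related to local constructibility~\cite{BenedettiZiegler}. The next lemma is a combinatorial version of the normalisation argument in~\cite{Thompson}.

\begin{lemma}\label{lem:deduction}
The complex $\CC$ has a deduction.
\end{lemma}

\begin{proof}
In each sphere of $\Sigma^+$, list the edges of a spanning tree. The other edges of the sphere form a dual spanning tree, and we list them by (b), working in from its leaves.

Now let $R$ be the closure of a component of $S^3-\Sigma^+$. If $R$ contains a vertex of $\T$, list one of its segments by (a), and the rest by (b) using the corner triangles. Otherwise, first list segments that join the components of $\del R$ in a tree. They are of type (a), since every sphere separates $S^3$. If $R$ has an octagon cell, use that cell to list its short segment. Then continue to list segments for as long as some rectangle or hexagon in $R$ has exactly one unlisted side. Suppose, for a contradiction, that some segment of $R$ is never listed.

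\setcounter{claimcounter}{0}
\begin{claim}
There is a normal sphere in the interior of $R$ that has all of $\del R$ on one side.
\end{claim}

\begin{claimproof}
In each 3-cell of $R$, divide the discs of $\Sigma^+$ in its boundary into classes, by joining two discs when a listed segment runs between them. Every segment with both ends in one class is listed. Indeed, a rectangle with one listed segment has both listed, and a hexagon with two listed segments has all three listed. This gives the assertion in central cells, prisms and parallel cells. In an octagon cell we also use that the short segment is listed.

In the boundary of the cell, take a regular neighbourhood of the union of each class, its listed segments, and the faces whose segments all belong to it. Span each boundary curve of these neighbourhoods by a disc. In a central cell, these curves separate one or two of the four triangles from the others. In a prism, they separate one of the three discs from the other two. In a parallel cell they separate the two discs, and in an octagon cell they cut off a triangle. Thus all the spanning discs are normal triangles and quadrilaterals. They fit together to form a normal surface $F$, which meets each unlisted segment twice.

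Let $Y$ be the part of $R$ between $\del R$ and $F$. It meets each cell in balls, one for each class. So $Y$ is connected, and $\pi_1(Y)$ is generated by loops in the arcs of $\del R$ and the listed segments. Each cycle that we used for these edges is null-homotopic in $Y$, so $Y$ is simply connected. Its boundary therefore consists of spheres, and any component of $F$ is as claimed.
\end{claimproof}

As $\Sigma$ is maximal, this sphere is parallel to a sphere $S$ of $\Sigma$. The product region between them contains no octagon and no other sphere of $\Sigma$, so it lies in $R$. By the claim, $\del R=S$. But then $R$ is an inner region of $\Sigma$ with connected boundary, and $\Sigma^+$ has an almost normal sphere in its interior. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:collapse}
Let $\K$ be the second barycentric subdivision of $\CC$. Removing the interior of one tetrahedron from $\K$ leaves a collapsible complex.
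\end{lemma}

\begin{proof}
We first show that a deduction gives a deduction for the barycentric subdivision in which (b) uses only triangles. Call an edge from the barycentre of a cell of dimension two or three to its boundary a \emph{spoke}. Replace an edge of type (a) by its two halves. Suppose that $e$ is of type (b), using a cycle in the boundary of a cell. List the spoke of that cell to one end of $e$, which is of type (a). Then list the spokes to the successive vertices along the rest of the cycle, each of which completes a triangle. Next list one half of $e$ by (a), and then the spoke to its midpoint and the other half by (b). At the end, list the remaining spokes of the 2-cells and then of the 3-cells. For each cell, one spoke is of type (a) if none is yet listed, and the others complete triangles.

So the simplicial complex $\K$ has a deduction that uses only triangles. Its edges of type (a) form a spanning tree, and we may list them first. Adding the other edges in turn, each with its triangle, builds a collapsible 2-complex $Z$ that contains the 1-skeleton. A regular neighbourhood of $Z$ is a ball, so its complement is a ball. This complement is a regular neighbourhood of the graph dual to the triangles not in $Z$, which is therefore a tree. Remove one tetrahedron and collapse along this tree onto $Z$.
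\end{proof}

In Appendix~\ref{app:pl} we prove the following. It is an analogue of King's construction of a polytopal triangulation from a height function~\cite{KingPolytopal}.

\begin{restatable}{prop}{proppl}\label{prop:pl}
Let $\Sigma^+$ be a complete collection in $\T$. Then $\T$ has a polytopal subdivision with $\poly(s(\Sigma^+))$ tetrahedra.
\end{restatable}

\begin{theorem}\label{thm:units}
Let $\T$ be a triangulation of $S^3$ that is partitioned into $n$ units, and let $W$ be the product of their weights. Then $\T$ has a polytopal subdivision with at most $C^nW^C$ tetrahedra, and every link in its 1-skeleton has crossing number at most $C^nW^C$.
\end{theorem}

\begin{proof}
The subdivision is given by Propositions~\ref{prop:collection} and~\ref{prop:pl}. If it has $N$ tetrahedra, then in a Schlegel diagram of the polytope the link is a polygon with at most $6N$ edges. A generic projection has at most $18N^2$ crossings.
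\end{proof}

Theorem~\ref{thm:polytopal} is the case in which every unit is a single tetrahedron.

\section{Crossing number is bounded in terms of the exterior}\label{sec:links}

The normal surfaces in a layered solid torus were studied by Jaco and Sedgwick~\cite{JacoSedgwick} and classified by Jaco and Rubinstein~\cite{JRLayered}. We need only the pieces of spheres in $S^3$, for which there is a short direct argument.

\begin{lemma}\label{lem:layers}
Suppose that a triangulation of $S^3$ contains $V=V(p,q)$ as an embedded solid torus. Then $V$ can be partitioned into at most three single tetrahedra and at most three blocks of weight $4p^3$. If the core of $V$ is knotted, then each normal or almost normal sphere either meets $V$ only in triangles, or meets $\del V$ in at least one meridian.
\end{lemma}

\begin{proof}
Let $\mu$ be the meridian and let $\lambda$ be the longitude that is null-homologous in the exterior of $V$. No edge has slope $\mu$. Call a layer \emph{special} if it is the innermost one, or if its edge $01$ or $23$ has slope $\lambda$. There are at most three special layers. The others form at most three runs of consecutive layers, and we will show that these runs are blocks. Let $S$ be a normal or almost normal sphere.

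\setcounter{claimcounter}{0}
\begin{claim}
The essential curves of $S$ on the top of any layer are either meridians or an even number of copies of $\lambda$. The latter occur only if the core is unknotted.
\end{claim}

\begin{claimproof}
The top is an embedded torus, which bounds a solid torus with the same core as $V$. Take an essential curve that is innermost on $S$. The adjacent piece of its disc lies on one side of the torus, and its other boundary curves are trivial. So the curve is null-homotopic on that side. If this is the inside, the slope is $\mu$. If it is the outside, the slope is $\lambda$ and the core is unknotted. Finally, the curves bound a surface in the solid torus, whose first homology is generated by $\lambda$. So the number of copies of $\lambda$ is even.
\end{claimproof}

In the notation of~\eqref{eq:layer}, each layer is of one of three types.
\begin{enumerate}
\item[(i)] $y_1=0$ and $y_2y_3=0$. Each disc then runs from an arc in the top to an arc in the bottom, so the top and bottom multicurves are isotopic. If there are no quadrilaterals, any essential curves have the slope of $01$ or $23$.
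\item[(ii)] $y_2=y_3\neq y_1$. By~\eqref{eq:layer}, the essential curves on the top and bottom have the slope of $01$ or $23$, and there is at least one such curve.
\item[(iii)] $y_1=1$ and $\{y_2,y_3\}=\{0,1\}$. By~\eqref{eq:layer}, there is exactly one essential curve on the top and exactly one on the bottom.
\end{enumerate}

\begin{claim}
A layer that is not special is of type (i). If curves of slope $\lambda$ occur on the top of any layer, then $\lambda$ is the slope of an edge.
\end{claim}

\begin{claimproof}
Consider a layer other than the innermost, so that Claim 1 applies to both its top and its bottom. If it is of type (ii), then $01$ or $23$ has slope $\lambda$, and the layer is special. Suppose that it is of type (iii). Both essential curves are then meridians. Let $(p',q')$ be the parameters of the solid torus that has this as its outermost layer. The triples are $(p'+k,q'+k,k)$ and $(q'+k',p'-q'+k',k')$ for some $k$ and $k'$. Counting points on the edge $02$ gives $k=k'$. So the second entry of the top equals the first entry of the bottom, and $y_2=y_1=1$. Then $y_3=0$, which gives $p'<q'$, a contradiction.

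For the second statement, take the deepest layer whose top contains curves of slope $\lambda$. By Claim 1 it is not of type (iii). If it were of type (i), it would be the innermost layer, and the first two entries of its bottom triple would be equal. The curves would then have slope $\mu$ or be parallel to $02$, which meets $\mu$ twice. Neither is $\lambda$. So the layer is of type (ii), and $\lambda$ is the slope of $01$ or $23$.
\end{claimproof}

Throughout a run of layers that are not special, $S$ therefore has the same number $r$ of essential curves, of the same slope. If $r=0$, then $y_2=y_3=0$ in every layer of the run, and there are only triangles. If $r>0$, the slope is not that of $01$ or $23$ in any of these layers, so every layer has quadrilaterals. Their number is the difference of the first two entries of the top triple. This is $r$ times the corresponding number for one curve, which is at most its intersection number with $01$, and so at most $4p^2$. Each prism joins a top face of its layer to a bottom face, so the prisms form two strings. The run has at most $p$ layers, and hence is a block of weight $4p^3$.

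Finally, suppose that the core is knotted. Curves of slope $\lambda$ do not occur, so the proof of Claim 2 shows that every layer other than the innermost is of type (i). If $S$ has no meridian on $\del V$, then it has no essential curve on the top of any layer, and these layers contain only triangles. In the innermost layer, the top triple gives $y_2=y_3$ and $u+y_3=v+y_1$, while the gluing gives $u+y_1=v+y_3$. So $y_1=y_2=y_3$, and all three are zero.
\end{proof}

We also need to put the boundary of the exterior in a standard form. The next lemma is proved in Appendix~\ref{app:tri}.

\begin{restatable}{lemma}{lemonevertex}\label{lem:onevertex}
Let $X$ have a triangulation with $t$ tetrahedra and boundary tori $T_1,\ldots,T_k$. Suppose that a slope on each $T_i$ is represented by a closed edge path of length $\ell_i$. Then $X$ has a triangulation with at most $Ct$ tetrahedra in which each $T_i$ has one vertex, and the slope meets its edges $p_i+q_i$, $p_i$ and $q_i$ times, where $1\leq q_i<p_i\leq C\ell_i$.
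\end{restatable}

\thmlink*

\begin{proof}
Apply Lemma~\ref{lem:onevertex} to the meridians, and attach $V(p_i,q_i)$ to the $i$th torus. This gives a triangulation of $S^3$ in which $L$ is isotopic to a union of edges, one from each innermost layer. We have $k\leq Ct$. By Lemma~\ref{lem:layers}, the triangulation can be partitioned into at most $Ct$ units, the product of whose weights is at most $\prod_i(4p_i^3)^3$. Now apply Theorem~\ref{thm:units}.
\end{proof}

For knots it remains to bound the meridian. The following lemma is essentially due to Jaco and Sedgwick~\cite{JacoSedgwick}, and the second half of the proof is theirs.

\begin{lemma}\label{lem:meridian}
Let the exterior $X$ of a non-trivial knot have a triangulation with $t$ tetrahedra and one boundary vertex. If the meridian meets the boundary edges $p+q$, $p$ and $q$ times, where $p>q\geq1$, then $p\leq C^t$.
\end{lemma}

\begin{proof}
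Attach $V=V(p,q)$ to $X$, and let $\Sigma^+$ be a complete collection in the resulting triangulation of $S^3$.

\setcounter{claimcounter}{0}
\begin{claim}
Some sphere of $\Sigma^+$ meets $\del V$ in a meridian.
\end{claim}

\begin{claimproof}
If not, then by Lemma~\ref{lem:layers} the collection meets $V$ in parallel copies of the disc that links its vertex. The central cells of $V$ form a solid torus, and we may take the core to lie in its interior. Take a deduction for $\CC$, and let $e$ be the first segment of these central cells to be listed. Both ends of $e$ lie on the outermost vertex-linking disc. In the deduction of Lemma~\ref{lem:deduction} the arcs of that disc are listed earlier, so $e$ is of type (b).

A cycle in the boundary of a hexagon or central cell of $V$ that contains one segment contains at least three. So none of these cells has been used up to and including the listing of $e$. Hence $e$ lies in $\del V$, and every cell used so far misses the core. The loop made of $e$ and a path in the vertex-linking disc is therefore null-homotopic in the complement of the core. It is homotopic there to an edge of $\del X$. This is impossible, since $\del X$ is incompressible.
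\end{claimproof}

The part of this sphere in $X$ is a normal or almost normal surface. Its boundary triple is $r(p,q,0)+k(1,1,1)$ with $r>0$. Apply Lemma~\ref{lem:linear} to the matching equations of $X$, using only the triangle types and the other disc types that occur in this surface. The surface is a sum of solutions with entries at most $C^t$. One of them has a boundary triple $b$ that is not a multiple of $(1,1,1)$.

For two triples $b$ and $b'$ in an oriented triangle, put $\omega(b,b')=\det((1,1,1),b,b')$. Given two solutions, sum $\omega$ over the four faces of every tetrahedron. The sum for one tetrahedron is zero. By bilinearity it is enough to check this for a normal triangle paired with any disc, where the two non-zero terms cancel, and for a disc paired with itself. The terms from interior faces cancel in pairs, and the two boundary faces give equal terms. So $\omega$ vanishes on the boundary triples of any two of our solutions.

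It follows that $b=\alpha(p,q,0)+\beta(1,1,1)$ with $\alpha\neq0$. Both $\alpha p$ and $\alpha q$ are differences of entries of $b$, so $\alpha$ is an integer and $p\leq C^t$.
\end{proof}

\thmknot*

\begin{proof}
We may assume that $K$ is non-trivial. By Lemma~\ref{lem:onevertex}, its exterior has a triangulation with at most $Ct$ tetrahedra to which Lemma~\ref{lem:meridian} applies. The meridian is then represented by an edge path of length $p+q\leq C^t$, and Theorem~\ref{thm:link} gives the result.
\end{proof}

For hyperbolic knots we use a version of the J{\o}rgensen--Thurston theorem (see~\cite{KobayashiRieck}) with some control on the boundary. It is also proved in Appendix~\ref{app:tri}.

\begin{restatable}{lemma}{lemthick}\label{lem:thick}
There is a constant $\epsilon\in(0,1)$ with the following property. Let $M$ be an orientable hyperbolic 3-manifold of finite volume. Its cusps and its closed geodesics of length less than $\epsilon$ have disjoint horoball and tubular neighbourhoods, whose flat boundary tori have total area at most $C\vol(M)$. The complement of these neighbourhoods has a triangulation with at most $C\vol(M)$ tetrahedra, in which a slope of flat length $\ell$ is represented by an edge path of length at most $C(1+\ell)$.
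\end{restatable}

\thmhyp*

\begin{proof}
Apply Lemma~\ref{lem:thick} to $M=S^3-K$. The triangulated manifold is the exterior of the link $L$ that consists of $K$ and the short geodesics, and $c(K)\leq c(L)$. By the Gromov--Thurston $2\pi$ theorem~\cite{BleilerHodgson}, the meridian of $K$ has flat length at most $2\pi$. If the tube about $\gamma$ has radius $\rho$, then its boundary has area $A_\gamma=2\pi\ell(\gamma)\sinh\rho\cosh\rho$. Its meridian has length $2\pi\sinh\rho\leq(2\pi A_\gamma/\ell(\gamma))^{1/2}$, and so is represented by an edge path of length at most $C(1+A_\gamma)/\ell(\gamma)$. There are at most $C\vol(M)$ tubes, and $\prod(1+A_\gamma)\leq\exp(\sum A_\gamma)\leq C^{\vol(M)}$. The result follows from Theorem~\ref{thm:link}.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:pl}}\label{app:pl}

A homeomorphism between triangulated polyhedra of dimension at most three has \emph{complexity} at most $N$ if it maps a subdivision with at most $N$ simplices linearly onto a subdivision of the target. We triangulate a complex of convex cells by barycentric subdivision. Let $\Delta$ be a tetrahedron. A 3-ball is \emph{$N$-standard} if it has a homeomorphism to $\Delta$ of complexity at most $N$. We use three facts.

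\begin{enumerate}
\item[(P1)] A composite of boundedly many homeomorphisms of complexity at most $N$, or of their inverses, has complexity $\poly(N)$. To see this, overlay the subdivisions.
\item[(P2)] Given a disc with $N$ triangles, any homeomorphism from its boundary to the boundary of a triangle that is linear on edges extends to a homeomorphism of complexity $O(N)$. This is Tutte's theorem in the form of~\cite{Floater}, applied to the barycentric subdivision. It follows that a 2-sphere with $N$ triangles has a homeomorphism to $\del\Delta$ of complexity $O(N)$, which we can choose to take a given simplicial disc to a facet.
\item[(P3)] A homeomorphism of complexity $N$ between the boundaries of two $N$-standard balls extends to one of complexity $\poly(N)$, by coning. The cone on a 2-sphere with $N$ triangles is $O(N)$-standard. A ball with boundedly many tetrahedra is $C$-standard, as there are finitely many such balls.
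\end{enumerate}

\begin{lemma}\label{lem:isotopy}
Let $\psi$ be an orientation-preserving homeomorphism of $\del\Delta$ of complexity $N$. There is a homeomorphism of $\del\Delta\times I$ of complexity $\poly(N)$ that is $\psi$ on $\del\Delta\times\{0\}$ and the identity on $\del\Delta\times\{1\}$.
\end{lemma}

\begin{proof}
Choose a triangle $\sigma$ on which $\psi$ is affine, such that $\sigma$ and $\psi(\sigma)$ each lie in the interior of a facet. Some homeomorphism $\Theta$ of $\del\Delta\times I$ is the identity on $\del\Delta\times\{1\}$ and agrees with $\psi$ on $\sigma\times\{0\}$. The source and target have triangulations of bounded size that agree on $\del\Delta\times\{1\}$ and have $\sigma\times\{0\}$ and $\psi(\sigma)\times\{0\}$, respectively, as faces. There are finitely many combinatorial possibilities for these data, so we can choose $\Theta$ to have bounded complexity. After composing with $\Theta^{-1}$, we may assume that $\psi$ is the identity on $\sigma$. Take the identity on $\sigma\times I$, and extend over the complementary ball by (P3).
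\end{proof}

\begin{lemma}\label{lem:flatten}
Let $\K$ be a simplicial 3-sphere with $N$ tetrahedra that becomes collapsible when the interior of one tetrahedron is removed. Then there is a homeomorphism from $\K$ to $\del(\Delta\times I)$ of complexity $\poly(N)$.
\end{lemma}

\begin{proof}
Reverse the collapse. Starting from a vertex, it adds simplices in pairs $(\sigma,\tau)$, where $\sigma$ is a free face of $\tau$. Order the vertices of the barycentric subdivision accordingly, putting the barycentre of $\tau$ just before that of $\sigma$, and that of the removed tetrahedron last. Let $f$ be the function that is linear on simplices and takes the value $j$ at the $j$th vertex.

The earlier vertices in the link of the barycentre of $\tau$ span a subdivision of $\del\tau$ with the interior of $\sigma$ removed. Those in the link of the barycentre of $\sigma$ span a cone on $\del\sigma$. Both complexes are contractible. So if the $j$th vertex $v$ is neither first nor last, the level set $f^{-1}(j)$ meets its link in a single circle.

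Consider the slab $A=f^{-1}[j-\frac12,j+\frac12]$. A simplex that does not contain $v$ meets $A$ in a polytope that is combinatorially a product with $I$, if it meets it at all. These polytopes make up a product $D\times I$. The rest of $A$ is the cone from $v$ on the sphere $D_-\cup(\del D\times I)\cup D_+$, where $D_\pm$ are the discs in which the two ends of the slab meet the star of $v$. By induction on $j$, the ends of each slab are spheres and $D$ is a disc.

By (P2), map $D$ to the union of three facets of $\Delta$, and take the product with the identity of $I$. Extend over $D_\pm$ by (P2), and over the cone by (P3). This gives a homeomorphism $A\to\del\Delta\times I$ of complexity $\poly(N)$. The first and last slabs are cones, and we map each to $\Delta$. Choose all these maps to be consistent with the orientations, and to take the lower end of each slab to $\del\Delta\times\{0\}$.

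The maps for two consecutive slabs differ on their common sphere by an orientation-preserving homeomorphism of complexity $\poly(N)$. Correct the upper map using Lemma~\ref{lem:isotopy}, or using (P3) for the last slab. This does not alter it at its upper end, so the corrections do not accumulate. There are $O(N)$ slabs, and stacking their images gives $\del(\Delta\times I)$.
\end{proof}

\proppl*

\begin{proof}
Put $s=s(\Sigma^+)$, and let $\K$ be as in Lemma~\ref{lem:collapse}. It has $O(s)$ tetrahedra.

We first compare $\K$ with the linear structure of $\T$. Make all the normal arcs straight. In the boundary of a tetrahedron, choose discs bounded by the curves of $\Sigma^+$ so that any two are nested or disjoint. Push each disc radially towards the barycentre, pushing larger discs further, and join it to its curve by a radial annulus. This realises $\Sigma^+$ so that each of its discs consists of boundedly many flat polygons. Each 3-cell of $\CC$ is then a ball with a linear triangulation of bounded size. By (P2) and (P3), applied cell by cell, there is a homeomorphism from $\T$ to $\K$ of complexity $O(s)$.

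By Lemmas~\ref{lem:collapse} and~\ref{lem:flatten}, a subdivision of $\T$ with $\poly(s)$ tetrahedra is therefore isomorphic to a linear triangulation of the boundary of the convex polytope $\Delta\times I\subset\RR^4$. We finish with a standard construction (compare~\cite{AdiprasitoIzmestiev}). Put the origin in the interior of this polytope. For each triangle of the triangulation, choose a non-zero linear functional $\phi_i$ that vanishes on it. The hyperplanes $\phi_i=0$ cut the triangulation into $\poly(s)$ convex cells. The norm $\sum_i|\phi_i|$ has the cones on these cells as its domains of linearity, so the boundary complex of its unit ball is isomorphic to this cell complex. The barycentric subdivision of the boundary of a polytope is polytopal~\cite{EwaldShephard}. This is the required subdivision of $\T$.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:onevertex} and~\ref{lem:thick}}\label{app:tri}

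\lemonevertex*

\begin{proof}
Subdivide twice, so that the boundary is simplicial. In each $T_i$, choose a subgraph $\Theta$ of the 1-skeleton that has no vertices of valence one and whose complement is an open disc. It is a subdivided theta graph or figure eight, and two simple cycles in it form a basis of $H_1(T_i)$. The slope has intersection number $O(\ell_i)$ with each of them.

By attaching a coned ball to the disc, we can replace its triangulation with the cone on its boundary. Each vertex of valence two in $\Theta$ now lies in four boundary triangles. We remove it from the boundary by attaching two tetrahedra, which merges two edges of $\Theta$. The number of tetrahedra used so far is linear in the number of triangles of $T_i$, and at most six boundary triangles remain. A bounded number of further tetrahedra leave one vertex. The three edges are then bounded combinations of our two cycles, so the slope meets each of them $O(\ell_i)$ times. At most two more layers ensure that $p_i>q_i\geq1$.
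\end{proof}

\lemthick*

\begin{proof}
Fix a Margulis constant. Choose $\epsilon$ so that every geodesic shorter than $\epsilon$ has a Margulis tube of radius at least $2$~\cite{Meyerhoff}. Let $U_1,U_2,\ldots$ be these tubes and the Margulis cusps, each shrunk by distance $1$. They are at distance at least $2$ from each other, and their boundaries have principal curvatures between $\frac12$ and $2$. The injectivity radius has a universal lower bound within distance $\frac12$ of their complement. The tori $\del U_i$ have disjoint collars of width $1$, so their total area is at most $C\vol(M)$.

Fix a small universal $\eta>0$, and choose a maximal $\eta$-separated set in each $\del U_i$. In $\mathbb H^3$, replace each lift of $U_i$ by the closed convex hull of the lifted points in its boundary. A supporting plane of the hull cuts off a cap that contains none of these points. By the curvature bounds, the cap has diameter $O(\eta)$. So the hulls descend to polyhedral neighbourhoods $U_i'$, whose faces have diameter $O(\eta)$ and boundedly many vertices. By convexity, normal projection is a homeomorphism from $\del U_i$ to $\del U_i'$, and it moves points a distance $O(\eta)$.

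Let $M'$ be the complement of the interiors of the $U_i'$. Take the Voronoi decomposition of a maximal $\eta$-separated set in the $\frac14$-neighbourhood of $M'$. At most $C\vol(M)$ cells meet $M'$. Each of them is a convex polyhedron of diameter at most $2\eta$ with boundedly many faces, and meets boundedly many faces of $\del M'$. Cut each cell along the planes of those faces and keep the pieces that lie in $M'$. Overlay the resulting subdivisions on common faces, triangulate the faces, and cone each piece from an interior point. This triangulates $M'$ with at most $C\vol(M)$ tetrahedra, and each ball of radius $\eta$ meets boundedly many of them.

Finally, divide a curve of length $\ell$ in $\del U_i$ into $O(1+\ell)$ arcs of length at most $\eta$. The projection of each arc meets boundedly many triangles of $\del U_i'$, so the whole curve is homotopic to an edge path of length $O(1+\ell)$.
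\end{proof}

\end{document}
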